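\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
The symplectic rational blow-up of a $4$-manifold is performed along a Lagrangian $2$-complex, the core of a rational homology ball $B_{p,q}$. For $p=2$ the core is a Lagrangian $\R P^2$. We show that the result is not determined, even up to finite ambiguity, by the symplectic manifold and the topological isotopy class of the core. A smooth surface of degree $10$ in $\PP(1,1,2,5)$, with its canonical K\"ahler form, contains infinitely many Lagrangian projective planes which are topologically isotopic, but whose rational blow-ups are pairwise non-diffeomorphic. The same happens for $B_{3,1}$ in the double plane branched along an octic, and for every $B_{p,q}$ in a suitable simply connected symplectic $4$-manifold.
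\end{abstract}

\title[Exotic Lagrangian cores]{Exotic Lagrangian Cores and Non-uniqueness of the Symplectic Rational Blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The rational blow-down was introduced by Fintushel and Stern \cite{FS1} and generalized by Park \cite{Pa}. For coprime integers $0<q<p$, the lens space $L(p^2,pq-1)$ bounds both a negative definite linear plumbing $C_{p,q}$ and a rational homology ball $B_{p,q}$, and the operation exchanges the first for the second. Symington \cite{Sy1,Sy2} made it symplectic. Khodorovskiy \cite{Kh} then defined its inverse, the \emph{symplectic rational blow-up}. Its input is a Lagrangian $2$-complex, called a \emph{core} or a \emph{pinwheel}, whose standard neighborhood is $B_{p,q}$ (see \cite{Kh} for $q=1$ and \cite{ES1} in general). For $p=2$ the core is a Lagrangian $\R P^2$, and the blow-up replaces it by a sphere of square $-4$.

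Much of the later work asks which cores exist, and the answers follow algebraic geometry closely. There, a core is the vanishing cycle of a Wahl singularity, and the rational blow-up is the minimal resolution of the singular surface. Evans and Smith proved that the cores in $\C P^2$ are of the types predicted by its degenerations \cite{ES1}. They also bounded $p$ in terms of $K^2$ when $[\omega]=K$ and $b^+>1$ \cite{ES2}; the hypothesis on $[\omega]$ is needed \cite{EU}. On the algebraic side, Alexeev's boundedness theorem \cite{Al} bounds more than the singularities: for fixed $K^2$, the singular surfaces with $K$ ample have finitely many diffeomorphism types. This leads to our question: \textbf{how many different rational blow-ups can one symplectic $4$-manifold have?}

The ordinary blow-up is unique up to diffeomorphism, and the known results on the rational blow-up point the same way. A core of given type is unique up to Hamiltonian isotopy in $\C P^2$ \cite{ABEHS} and in $B_{p,q}$ \cite{ABH}. Borman, Li and Wu \cite{BLW} obtained both smooth unknottedness and smooth knotting results for Lagrangian projective planes in rational manifolds. The rational blow-up does not see this knotting, because every rational blow-up of a rational manifold is rational \cite{PS}. We show that in general the rational blow-up is as far from unique as it can be.

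\begin{defn}\label{d:exotic}
Let $\LL_1,\LL_2,\dots$ be Lagrangian cores of type $(p,q)$ in a closed symplectic $4$-manifold $X$, with standard neighborhoods $\varphi_i:B_{p,q}\hookrightarrow X$. We call the sequence \emph{exotic} if:
\begin{enumerate}[(i)]
\item for all $i,j$ there is a homeomorphism $h$ of $X$, isotopic to the identity, with $h\circ\varphi_i=\varphi_j$;
\item the rational blow-ups along the $\LL_i$ are pairwise non-diffeomorphic, and so are the exteriors $X-\operatorname{int}\varphi_i(B_{p,q})$.
\end{enumerate}
\end{defn}

Thus the cores are topologically isotopic and their rational blow-ups are homeomorphic, but no diffeomorphism of $X$ carries one ball to another. For $p=2$ the balls are tubular neighborhoods, so no diffeomorphism carries one projective plane to another.

\begin{thmA}
Give each of the following surfaces a K\"ahler form in its canonical class.
\begin{enumerate}[(a)]
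\item A smooth surface of degree $10$ in $\PP(1,1,2,5)$ contains an exotic sequence of Lagrangian projective planes.
\item The double cover of $\C P^2$ branched along a smooth octic contains an exotic sequence of Lagrangian cores of type $(3,1)$.
\end{enumerate}
\end{thmA}

\begin{thmB}
For all coprime $0<q<p$ there is a closed simply connected symplectic $4$-manifold which contains an exotic sequence of Lagrangian cores of type $(p,q)$.
\end{thmB}

Read backwards, these theorems say that the symplectic rational blow-down can turn infinitely many homeomorphic, non-diffeomorphic manifolds into a single one. The surfaces in Theorem~A are classical ones, with $(K^2,p_g)=(1,2)$ and $(2,3)$, and they lie in the range where \cite{ES2} applies. So the bound on singularity types carries over to symplectic geometry, while the rest of Alexeev's theorem does not.

\begin{corC}
In Theorem~A, all but finitely many of the rational blow-ups admit no complex structure compatible with their orientation. Moreover, there are infinitely many pairwise non-diffeomorphic symplectic $4$-orbifolds with $[\omega]=K$, $K^2=1$ and a single singular point, of type $\frac14(1,1)$, which all have the same K\"ahler surface as their symplectic smoothing.
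\end{corC}

We do not claim that the manifolds in Theorem~B are minimal or K\"ahler, and our method says nothing about Lagrangian spheres.

The cores come from a region of $X$ with a Hamiltonian circle action, which we call a \emph{neck}. Its reduced space is a torus with two special points, the images of a fixed point and of an orbit with stabilizer $\Z/p$. Every arc joining these points lifts to a core. The rational blow-up along this core is a fiber sum of two fixed manifolds, with a gluing map that records how the arc winds around the torus. Seiberg--Witten invariants detect the winding.

Several ingredients are known. Cores lying over arcs are Symington's visible surfaces \cite{Sy3,Ev}. The dependence of a fiber sum of elliptic surfaces on its gluing map was studied by Hamilton \cite{Ha}, and divisibility of basic classes is a standard way to separate such manifolds, as in \cite{MT}. Vidussi \cite{Vi} used Seiberg--Witten invariants of fiber sums to find infinitely many knotted Lagrangian tori. A regluing that turns out to be symplectically trivial also underlies the recent symplectomorphism between Horikawa surfaces of Akhmedov, Auroux and Katzarkov \cite{AAK}. What is new here is the neck, which makes the regluing trivial on $X$ but not on its rational blow-up, and the fact that necks occur in canonically polarized surfaces.

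Section~\ref{sec:bg} collects background. In section~\ref{sec:main} we define necks and prove that a suitable neck produces an exotic sequence, postponing one Seiberg--Witten computation to section~\ref{sec:sw}. We construct necks in section~\ref{sec:A}, which proves Theorem~A and Corollary~C, and in section~\ref{sec:B}, which proves Theorem~B.

\section{Background}\label{sec:bg}

\subsection{Description of $B_{p,q}$ and $C_{p,q}$}\label{sec:bpq}
We use the almost toric description from \cite{Sy2,Sy3} and \cite{Ev}. Let $\Pi\subset\R^2$ be the wedge spanned by $(0,1)$ and $(p^2,pq-1)$. It is the moment image of a cyclic quotient singularity with link $L(p^2,pq-1)$. In the coordinates $(\mu_1,\mu_2)$ of $\R^2$ put
\[
H=q\mu_1-p\mu_2 ,
\]
so that $H$ vanishes on the ray through $(p,q)$. The base diagram of $B_{p,q}$ is a neighborhood of the vertex of $\Pi$, with one node on this ray and a cut from the node to the vertex. The core lies over the cut. The function $H$ is single-valued and generates a circle action on $B_{p,q}$. The types $(p,q)$ and $(p,p-q)$ give the same ball.

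The plumbing $C_{p,q}$ is toric. Its polygon is obtained by truncating the vertex of $\Pi$ by edges with primitive directions $d_1,\dots,d_\ell$. Put $d_0=(0,-1)$ and $d_{\ell+1}=(p^2,pq-1)$, and take the convex hull of the nonzero lattice points in the cone spanned by these two vectors. Then $d_0,\dots,d_{\ell+1}$ are the successive lattice points on the compact part of its boundary. The rational blow-up replaces the first base diagram by the second. In particular it is equivariant for the circle action.

\begin{lemma}\label{l:toric}
The truncation can be chosen so that the ray $\{H=0\}$ crosses the interior of an edge whose direction $d_j$ has $H(d_j)=1$. The two halves of the truncated wedge then have the same normal fans as the minimal resolutions of $\Pi\cap\{H\le -c\}$ and $\Pi\cap\{H\ge c\}$, for $c>0$.
\end{lemma}

\begin{proof}
We have $H(d_0)=H(d_{\ell+1})=p$ and $d_{\ell+1}-d_0=p\cdot(p,q)$. So the cone meets the line $\{H=1\}$ in a segment of lattice length one whose endpoints are not lattice points. This segment contains exactly one lattice point. Since $H\ge1$ at all nonzero lattice points of the cone, that point is some $d_j$, and $H(d_i)\ge2$ for $i\ne j$. Cut off the vertex first by an edge in direction $d_j$, which crosses the ray, and make the other edges much shorter.

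The half $\{H\le0\}$ has edge directions $d_0,\dots,d_j,(p,q)$. It is smooth at the new corner, because $\det(d_j,(p,q))=H(d_j)=1$. Hence $d_{j-1}+(p,q)=b\,d_j$, where $-b$ is the square of the sphere over the halved edge. Applying $H$ gives $b=H(d_{j-1})\ge2$. The spheres over the earlier edges belong to $C_{p,q}$ and also have square at most $-2$. So this resolution is minimal. The other half is treated in the same way.
\end{proof}

\subsection{Review of Seiberg--Witten invariants}
Let $Z$ be a closed oriented $4$-manifold with $b^+>1$. We regard its Seiberg--Witten invariant $\SW_Z$ as an element of the group ring of $H_2(Z;\Z)/\text{torsion}$, defined up to sign, and write $t^A$ for the monomial of a class $A$. Let $P(Z)\subset H_2(Z;\R)$ be its Newton polytope. If $Z$ is symplectic, then the classes $\pm K_Z$ have nonzero coefficient \cite{T1}. When $\SW_Z\neq0$ we define
\[
w(Z)=\sup\bigl\{c\ :\ P(Z)\text{ contains a translate of the segment }[0,cA]\bigr\},
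\]
where $A$ ranges over the nonzero integral classes. This is a finite number and an invariant of the oriented diffeomorphism type.

Let $Y_-$ and $Y_+$ be compact oriented $4$-manifolds with boundary $T^3$ and $b_1=0$, and let $Z=Y_-\cup Y_+$ be glued by any orientation-reversing diffeomorphism. By duality $H_3(Y_\pm,\partial Y_\pm;\Q)=0$, so the maps
\begin{equation}\label{eq:inj}
H_2(T^3;\Q)\longrightarrow H_2(Y_\pm;\Q)\longrightarrow H_2(Z;\Q)
\end{equation}
are injective. In particular $b^+(Z)\ge3$. We need the following form of Taubes' gluing theorem; see also \cite{FS2}.

\begin{thm}[Taubes \cite{T2}]\label{t:glue}
Every such $Y$ has a relative invariant $\SW_Y$ in the group ring of $H_2(Y;\Z)/\mathrm{torsion}$, defined up to sign, with these properties.
\begin{enumerate}[(a)]
\item For $Z=Y_-\cup Y_+$, the invariant $\SW_Z$ is the product of the images of $\SW_{Y_-}$ and $\SW_{Y_+}$.
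\item Let $F\subset Z$ be a torus of square zero with $[F]\ne0$ in $H_2(Z;\Q)$, let $b^+(Z)>1$, and let $Y=Z-\nu F$. Then the image of $\SW_Y$ is $\pm(t^F-t^{-F})\SW_Z$.
\item If $Y$ is the complement of a regular fiber in the elliptic surface $E(1)$, then $\SW_Y=\pm1$.
\end{enumerate}
\end{thm}

In \cite{T2} the relative invariant is at first a power series that may depend on a chamber. For $b_1(Y)=0$, parts (a) and (c) together with \eqref{eq:inj} show that it is a Laurent polynomial and independent of the chamber.

\subsection{Review of topological classification}
\begin{thm}[Boyer \cite{Boy}]\label{t:boyer}
Let $E$ and $E'$ be compact, oriented, simply connected smooth $4$-manifolds whose boundaries are rational homology spheres. Let $f:\partial E\to\partial E'$ be an orientation-preserving homeomorphism and $A:H_2(E)\to H_2(E')$ an isometry. Suppose that $A$ induces $f_*$ on the groups $H_2(E)^*/H_2(E)=H_1(\partial E)$ and $H_2(E')^*/H_2(E')=H_1(\partial E')$. Then $f$ extends to a homeomorphism $E\to E'$ inducing $A$.
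\end{thm}

\begin{thm}[Perron \cite{Pe}, Quinn \cite{Qu}; see also \cite{GGHKP}]\label{t:quinn}
An orientation-preserving homeomorphism of a closed simply connected $4$-manifold which acts trivially on $H_2$ is isotopic to the identity.
\end{thm}

\section{Exotic cores -- main theorem}\label{sec:main}

\subsection{Necks}
\begin{defn}\label{d:neck}
Let $X$ be a closed symplectic $4$-manifold. A \emph{$(p,q)$-neck} is a decomposition $X=M_-\cup N\cup M_+$ into connected compact pieces, together with a Hamiltonian circle action on $N$. Its moment map $H:N\to[-\eps,\eps]$ must satisfy $H^{-1}(\pm\eps)=\partial M_\pm$, and we require:
\begin{enumerate}[(i)]
\item there is exactly one fixed point $o$; it has weights $(1,-1)$, and $H(o)=0$;
\item apart from $o$, each level of $H$ contains exactly one non-free orbit; its stabilizer is $\Z/p$, and the generator rotates the symplectic slice by $\pm2\pi q/p$;
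\item the reduced spaces are tori.
\end{enumerate}
\end{defn}

Near $o$ there are Darboux coordinates $(u,v)\in\C^2$ with $H=\pi(|u|^2-|v|^2)$, and $(uv,H)$ are coordinates on $N/S^1$. Near an exceptional orbit, with slice coordinate $\zeta$, we use $(\zeta^p,H)$. With these charts $N/S^1$ is a smooth $3$-manifold on which $H$ is a submersion. So we may fix an identification
\[
N/S^1=F\times[-\eps,\eps],\qquad F\text{ a torus},
\]
compatible with the charts. The exceptional orbits lie over $\{x\}\times[-\eps,\eps]$, and $o$ lies over $(x',0)$, for two distinct points $x,x'\in F$.

Collapsing the orbits in $\partial M_\pm$ (symplectic cutting) gives closed symplectic orbifolds $V_\pm$. Each contains a copy of $F$ and has one singular point, a cyclic quotient point of order $p$ at $x$. Let $Z_\pm$ be the minimal resolution of $V_\pm$. It is a symplectic manifold. We again write $F\subset Z_\pm$ for the proper transform, a smooth torus which meets one end of the exceptional chain once. Put $Y_\pm=Z_\pm-\nu F$.

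\begin{defn}\label{d:adm}
A neck is \emph{admissible} if:
\begin{enumerate}
\item[(A1)] $F$ has square zero in $Z_-$ and in $Z_+$;
\item[(A2)] for each sign, either $b^+(Z_\pm)>1$, or $(Z_\pm,F)$ is diffeomorphic to an Enriques surface with a smooth elliptic curve;
\item[(A3)] $M_-$ is simply connected, and $\pi_1(M_+)$ is finite and is the image of $\pi_1(\partial M_+)$.
\end{enumerate}
\end{defn}

Since $M_\pm$ is the complement in $Y_\pm$ of a neighborhood of some surfaces, $\pi_1(M_\pm)\to\pi_1(Y_\pm)$ is onto. So for an admissible neck, $Y_\pm$ has boundary $T^3$ and $b_1(Y_\pm)=0$.

\subsection{Statement of the main theorem}
\begin{thm}\label{t:main}
If $X$ has an admissible $(p,q)$-neck, then $X$ is simply connected and contains an exotic sequence of Lagrangian cores of type $(p,q)$.
\end{thm}

By an \emph{arc} we mean an embedded arc $\delta\subset F$ from $x$ to $x'$ which is radial near its ends in the charts above. Let $\LL_\delta\subset N$ be the preimage of $\delta\times\{0\}$. Choose a closed disk $\Delta\subset F$ containing $\delta$ in its interior, and let $B_\delta$ be the preimage of $\Delta\times[-\eps/2,\eps/2]$, with corners rounded. Theorem~\ref{t:main} will follow from three lemmas and a proposition.

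\begin{lemma}\label{l:core}
$\LL_\delta$ is a Lagrangian core of type $(p,q)$, and $B_\delta$ is a standard neighborhood of it. The circle action on $B_\delta$ is that of section~\ref{sec:bpq}.
\end{lemma}

Let $Z_\delta$ be the rational blow-up along $\LL_\delta$, performed with a small truncation as in Lemma~\ref{l:toric}. The circle action and the function $H$ extend over the inserted plumbing. Let $T=H^{-1}(0)\subset Z_\delta$.

\begin{lemma}\label{l:sum}
$T$ is a circle bundle over $F$, and it divides $Z_\delta$ into copies of $Y_-$ and $Y_+$. Over $F-\Delta$, the identifications of $T$ with $\partial Y_\pm$ are given by the product structure of the neck.
\end{lemma}

So $Z_\delta$ is a fiber sum of $Z_-$ and $Z_+$, and only the gluing depends on $\delta$. For $\xi\in H_1(F)$ let $R(\xi)\in H_2(T)$ be the class of the \emph{rim torus}, the preimage of a curve in the class $\xi$. Fix once and for all trivializations $\tau_\pm$ of the normal bundles of $F\subset Z_\pm$. They give push-offs $F_\pm\subset\partial Y_\pm=T$.

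\begin{lemma}\label{l:frame}
There is a class $\eta\in H_1(F,\{x,x'\})$ with $\partial\eta=x'-x$ such that, for every arc $\delta$ and a fixed sign convention for $R$,
\[
F_--F_+=R(\eta-\delta)\quad\text{in }H_2(T).
\]
\end{lemma}

\begin{prop}\label{p:sw}
There are arcs $\delta_m$ such that $w(Z_{\delta_m})\to\infty$ and each polytope $P(Z_{\delta_m})$ has dimension at least two.
\end{prop}

We prove the lemmas now, and Proposition~\ref{p:sw} in section~\ref{sec:sw}.

\begin{proof}[Proof of Lemma~\ref{l:core}]
Choose a function $G$ on $\Delta$ which equals $|\zeta|^2$ near $x$, has no other critical point, and is constant on $\partial\Delta$. We also ask that $G$ increase along $\delta$ and be an affine function of $uv$ near $x'$. Pulled back to $B_\delta$, it is invariant, so it Poisson-commutes with $H$. The singular points of $(H,G)$ are the exceptional orbits, which are elliptic of corank one, and the point $o$, which is of focus-focus type. Thus $(H,G)$ is an almost toric fibration whose base has one edge and one node.

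The function $H$ is a single-valued action coordinate, so the eigenline of the node is $\{H=0\}$. The set $\LL_\delta$ is the visible Lagrangian over the segment of this line from the edge to the node. Near the edge choose action coordinates in which $\mu_1$ generates the collapsing circle, and write $H=q'\mu_1-p'\mu_2$. Then the stabilizer over the edge has order $|p'|$ and rotates the slice by $\pm2\pi q'/p'$. By Definition~\ref{d:neck}(ii), the coordinates can be chosen so that $(p',q')$ is $(p,q)$ or $(p,p-q)$. Cut along the segment, the base is therefore a neighborhood of the cut in the diagram of section~\ref{sec:bpq}. The base diagram determines the manifold \cite{Sy3}, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:sum}]
The level $H=0$ meets the boundary of the truncated wedge only on the edge $d_j$. The stabilizer there has order $H(d_j)=1$, so the action on $T$ is free. The quotient is $F$ with $\Delta$ replaced by another disk.

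Let $\bar X$ be the orbifold obtained by replacing the base diagram of $B_\delta$ with the untruncated wedge. For $c\in[-\eps,0)$, let $V(c)$ be the lower half of its symplectic cut at the level $c$. There are no fixed points at these levels, so the orbifolds $V(c)$ are all diffeomorphic to $V(-\eps)=V_-$. For $c$ near $0$, the singular point of $V(c)$ lies over the corner of $\Pi\cap\{H\le c\}$. Resolving this corner minimally gives a polygon $Q_0$, and turns $V(c)$ into $Z_-$.

Let $Q_1$ be the half $\{H\le0\}$ of the truncated wedge. By Lemma~\ref{l:toric}, $Q_0$ and $Q_1$ have the same normal fan. The convex combinations $Q_s=(1-s)Q_0+sQ_1$ are thus smooth polygons, and away from the vertex of $\Pi$ they agree with $\Pi\cap\{H\le(1-s)c\}$. Outside $B_\delta$ the neck has no fixed points, so we can cut it at the level $(1-s)c$ and glue in the toric piece over $Q_s$. This gives a smooth family of closed manifolds, each containing a torus $F$. It joins $(Z_-,F)$ to the lower half of the cut of $Z_\delta$ at the level $0$. Removing $\nu F$ identifies $Y_-$ with the lower side of $T$. Over $F-\Delta$ the family is trivialized by the product structure of the neck. The upper side is treated in the same way.
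\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:frame}]
Put $F^\circ=F-\{x,x'\}$. Over $F^\circ\times[-\eps,\eps]$ the neck is a principal circle bundle. The framing $\tau_\pm$ trivializes the level $\pm\eps$ over $F-\{x\}$. The ratio of the two trivializations is a map $F^\circ\to S^1$, whose class in $H^1(F^\circ;\Z)$ does not involve $\delta$. Let $\eta\in H_1(F,\{x,x'\})$ be the dual class. The circle bundle over a small sphere around $(x',0)$ is the Hopf bundle, so the ratio has degree $\pm1$ around $x'$. Changing the sign of $\eta$ if necessary, we get $\partial\eta=x'-x$.

Now $\eta-\delta$ is a class in $H_1(F)$, and it has the same intersection numbers as $\eta$ with loops in $F-\Delta$. By Lemma~\ref{l:sum}, $\tau_-$ and $\tau_+$ give two trivializations of $T\to F$, whose ratio over $F-\Delta$ is the map above. The restriction $H^1(F)\to H^1(F-\Delta)$ is an isomorphism, so this ratio is dual to $\pm(\eta-\delta)$, with a sign independent of $\delta$. The two sections $F_-$ and $F_+$ therefore differ by the rim torus over this class.
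\end{proof}

\subsection{Showing that the cores are topologically isotopic}
\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $E_\delta=X-\operatorname{int}B_\delta$. It deformation retracts onto $M_-\cup W\cup M_+$, where $W$ is the preimage of $(F-\operatorname{int}\Delta)\times[-\eps,\eps]$. The space $M_-\cup W$ retracts onto $M_-$, so it is simply connected. The boundary $\partial M_+$ is the union of $W\cap\partial M_+$ and a solid torus. By (A3), it follows that $\pi_1(W\cap\partial M_+)\to\pi_1(M_+)$ is onto. Van Kampen's theorem now gives $\pi_1(E_\delta)=1$. The groups $\pi_1(B_{p,q})$ and $\pi_1(C_{p,q})$ are generated by the boundary, so $X$ and $Z_\delta$ are simply connected as well.

Take the arcs of Proposition~\ref{p:sw}. The manifolds $Z_{\delta_m}$ have infinitely many oriented diffeomorphism types, hence infinitely many unoriented ones. A lens space has finite mapping class group \cite{Bon}, so one exterior gives rise to only finitely many rational blow-ups. After passing to a subsequence, condition (ii) of Definition~\ref{d:exotic} holds.

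Let $\varphi_m:B_{p,q}\to B_{\delta_m}$ be the standard parametrization. We have $H_3(X,E_{\delta_m})=H^1(B_{p,q})=0$ and $H_2(X,E_{\delta_m})=H^2(B_{p,q})=\Z/p$. Hence $\Lambda_m=H_2(E_{\delta_m})$ is a sublattice of index $p$ in $H_2(X)$, and $\varphi_m$ gives an isomorphism $\Lambda_m^*/\Lambda_m\cong H_1(\partial B_{p,q})$. There are finitely many such sublattices and finitely many such isomorphisms. Passing to a further subsequence, we may assume that both are independent of $m$.

Theorem~\ref{t:boyer} now extends the boundary map $\varphi_n\varphi_m^{-1}$ to a homeomorphism $E_{\delta_m}\to E_{\delta_n}$ inducing the identity of $\Lambda_m=\Lambda_n$. Together with $\varphi_n\varphi_m^{-1}$ on the balls, this defines a homeomorphism $h$ of $X$ with $h\varphi_m=\varphi_n$. It acts trivially on a finite index subgroup of the free group $H_2(X)$, hence on all of $H_2(X)$. By Theorem~\ref{t:quinn} it is isotopic to the identity. This is condition (i).
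\end{proof}

\section{Proof of Proposition~\ref{p:sw}}\label{sec:sw}

Let $P(Y_\pm)\subset H_2(Y_\pm;\R)$ be the Newton polytope of $\SW_{Y_\pm}$. We first find a segment in each of these polytopes. The classes $r_\pm$ below depend only on $(Z_\pm,F,\tau_\pm)$, and not on an arc.

\begin{lemma}\label{l:seg}
There are classes $r_\pm\in H_1(F;\Q)$ such that $P(Y_\pm)$ contains a translate of the segment from $0$ to $2(F_\pm+R(r_\pm))$.
\end{lemma}

\begin{proof}
We drop the signs. The kernel of $j:H_2(Y;\Q)\to H_2(Z;\Q)$ is the image of $H_3(Z,Y;\Q)=H_1(F;\Q)$, so it consists of the rim classes. It is therefore enough to find two rational points of $P(Y)$ whose difference is mapped to $2F$. Note that $F\neq0$ in $H_2(Z;\Q)$, since it meets a sphere of the exceptional chain once.

Suppose $b^+(Z)>1$. Since $Z$ is symplectic, $\SW_Z\ne0$. By Theorem~\ref{t:glue}(b), $j(P(Y))$ contains the Newton polytope of $(t^F-t^{-F})\SW_Z$. That polytope is the Minkowski sum of $[-F,F]$ and $P(Z)$, so it contains two lattice points which differ by $2F$. They have rational preimages in the rational polytope $P(Y)$.

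Suppose instead that $Z$ is an Enriques surface and $F$ an elliptic curve. Let $Z'$ be the symplectic sum \cite{Go} of $Z$ and $E(1)$ along $F$ and a fiber. By Theorem~\ref{t:glue}(a) and (c), $\SW_{Z'}$ is the image of $\pm\SW_Y$. The classes $\pm K_{Z'}$ are basic. By \eqref{eq:inj}, they come from two points $\pm\kappa\in P(Y)$.

It remains to check that $j(\kappa)=F$. Given $A\in H_2(Z)$, choose $A'\in H_2(E(1))$ with $A'\cdot F=A\cdot F$, and glue representatives to get a class $A\#A'$ in $Z'$. Since $K_Z$ is torsion and $K_{E(1)}=-F$,
\[
j(\kappa)\cdot A=K_{Z'}\cdot(A\#A')=K_Z\cdot A+K_{E(1)}\cdot A'+2F\cdot A=F\cdot A .
\]
So $j(\kappa)=F$, and $\kappa,-\kappa$ are the required points.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:sw}]
Put $A_\pm=F_\pm+R(r_\pm)\in H_2(T;\Q)$, and regard these as classes in $Z_\delta$ by \eqref{eq:inj}. By Lemma~\ref{l:sum} and Theorem~\ref{t:glue}(a), $P(Z_\delta)$ is the Minkowski sum of $P(Y_-)$ and $P(Y_+)$. By Lemma~\ref{l:seg}, it contains a translate of the parallelogram spanned by $2A_-$ and $2A_+$. By Lemma~\ref{l:frame}, one diagonal of this parallelogram is
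\[
2(A_--A_+)=2R(\eta-\delta+r_--r_+).
\]

Fix an arc $\delta_0$, and write $\eta-\delta_0+r_--r_+=c\,v$ with $c\in\Q$, $c\ge 0$ and $0\ne v\in H_1(F;\Z)$. Pushing $x'$ around loops in $F-\{x\}$ changes the class of an arc by any element of $H_1(F;\Z)$, and keeps the arc embedded. So for each $m\ge1$ there is an arc $\delta_m$ in the class $\delta_0-mv$. For this arc the diagonal is $2(c+m)R(v)$. The class $R(v)$ is integral, and it is nonzero by \eqref{eq:inj}. Hence
\[
w(Z_{\delta_m})\ge2(c+m).
\]
Finally, $A_--A_+$ is a nonzero rim class while $A_-$ is not a rim class. So the parallelogram is nondegenerate.
\end{proof}

\section{Necks in complex surfaces}\label{sec:A}

We treat both parts of Theorem~A together, with $p=2$ in part (a) and $p=3$ in part (b). In a weighted projective space $\PP$ with coordinates $(x_0:x_1:y:z)$, consider the pencil $X_\sigma=\{f=\sigma g\}$ given by:
\[
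\begin{array}{c|c|c|c}
p&\PP&f&g\\ \hline
2&\PP(1,1,2,5)&z^2-x_1^8y-x_0^4y^3&x_0^{10}+y^5\\
3&\PP(1,1,1,4)&z^2-x_1^7y-x_0^4x_1y^3&x_0^8+y^8
\end{array}
\]
Give $\PP$ the K\"ahler form obtained by symplectic reduction from $\C^4$, in the class $\mathcal O(1)$. By adjunction, this restricts to the canonical class on smooth members of the linear system. By Moser's theorem, all smooth members with K\"ahler forms in this class are symplectomorphic. So it suffices to find an admissible neck in one smooth $X_\sigma$.

\subsection{The neck in $X_0$}
The singular surface $X_0$ is invariant under the $\C^*$-action
\[
\lambda\cdot(x_0:x_1:y:z)=(\lambda^{-1}x_0:x_1:\lambda^2y:\lambda z),
\]
because every monomial of $f$ has weight $2$. Let $a_0,\dots,a_3$ be the weights of $\PP$. On the sphere $a_0|x_0|^2+a_1|x_1|^2+a_2|y|^2+a_3|z|^2=1$, the moment map of the circle is, up to a constant factor,
\[
H=-|x_0|^2+2|y|^2+|z|^2 .
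\]
Differentiating $f$ shows that $X_0$ is singular only at $Q_-=(1:0:0:0)$ and $Q_+=(0:0:1:0)$. We have $H(Q_-)=-1$ and $H(Q_+)\ge1$. So $N=X_0\cap\{|H|\le1/2\}$ is smooth. We check the conditions of Definition~\ref{d:neck}.

(i) The fixed points in $\PP$ are the four coordinate points, and $(0:0:0:1)\notin X_0$. The only one in $N$ is $o=(0:1:0:0)$, where $H=0$. Near $o$ the equation $f=0$ can be solved for $y$. So $z$ and $x_0$ are local coordinates, with weights $1$ and $-1$.

(ii) A point with $x_1\ne0$ can have nontrivial stabilizer only if $x_0=z=0$, and then it is $o$. A point of $N$ with $x_1=0$ has $x_0\ne0$. In the chart $x_0=1$, the weights of $(x_1,y,z)$ are $(1,4,6)$ for $p=2$ and $(1,3,5)$ for $p=3$. The locus $x_1=0$ in this chart is the curve $z^2=y^3$, respectively $z=0$. Apart from $Q_-$ it is a single $\C^*$-orbit, with stabilizer $\Z/p$. For $p\le3$ the only possible slice weights are $\pm1$.

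(iii) The reduced space at a negative level is the curve $f=0$ in $\PP(1,4,6)$, respectively $\PP(1,3,5)$. Setting $x_1=1$, we find in both cases the curve $z^2=y+y^3$ with one point added. This is a torus.

\subsection{The neck in $X_\sigma$}
The polynomial $g$ does not vanish at $Q_\pm$. So for small $\sigma\neq0$ the surface $X_\sigma$ is smooth, and near $Q_\pm$ it is the smoothing $f=\sigma\cdot(\text{unit})$. Away from $Q_\pm$ it converges smoothly to $X_0$, through cohomologous symplectic forms. Moser's argument on a slightly larger compact piece of $X_0$ gives a symplectic embedding $N\to X_\sigma$ close to the inclusion. We transport the circle action by this embedding.

The regions $\{H\le-1/2\}$ and $\{H\ge1/2\}$ of $\PP$ lie in the charts $x_0\ne0$ and $y\ne0$, where they are weighted balls around $Q_-$ and $Q_+$. So the two components $M_\pm$ of the complement of $N$ in $X_\sigma$ are the Milnor fibers of the quasi-homogeneous singularities at $Q_\pm$, with the standard circle actions on their boundaries. When $p=2$, the chart $y=1$ is $\C^3/\pm1$. There $M_+$ is the quotient of the Milnor fiber of $z^2-x_0^4-x_1^8$ by the free action of $\pm1$.

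Milnor fibers of isolated hypersurface singularities in $\C^3$ are simply connected and have connected boundary \cite{Mi}. This gives (A3).

Collapsing the boundary orbits of such a Milnor fiber gives its weighted projective closure. With a new coordinate $s$ of weight one, and $F=\{s=0\}$, we obtain:
\[
\begin{array}{c|c|l|l|c}
p& &\text{equation}&\text{weights}&F^2\\ \hline
2&V_-&z^2=x_1^8y+y^3+s^{12}&(x_1,y,z,s)=(1,4,6,1)&1/2\\
2&\widetilde V_+&z^2=x_0^4+x_1^8+s^8&(x_0,x_1,z,s)=(2,1,4,1)&1\\
3&V_-&z^2=x_1^7y+x_1y^3+s^{10}&(x_1,y,z,s)=(1,3,5,1)&2/3\\
3&V_+&z^2=x_0^4x_1+x_1^7+s^{14}&(x_0,x_1,z,s)=(3,2,7,1)&1/3
\end{array}
\]
In the second row, $V_+=\widetilde V_+/\iota$ with $\iota(x_0:x_1:z:s)=(-x_0:-x_1:-z:s)$, so $F^2=1/2$ in $V_+$. Passing to the minimal resolution lowers $F^2$ by a number strictly between $0$ and $1$ (see \eqref{eq:corr} below), and the result is an integer. In all four cases $0<F^2<1$, so (A1) holds.

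In the first, third and fourth rows, the canonical sheaf is $\mathcal O$, $\mathcal O$ and $\mathcal O(1)$ respectively. Each has a nonzero section, and quotient singularities are rational. Hence $p_g(Z_\pm)\ge1$ and $b^+(Z_\pm)\ge3$ in these cases.

In the second row, $\widetilde V_+$ is a K3 surface with two ordinary double points. The involution $\iota$ acts on it freely. Indeed, a fixed point requires $c\in\C^*$ with
\[
(-x_0,-x_1,-z,s)=(c^2x_0,\,cx_1,\,c^4z,\,cs).
\]
If $s\ne0$, then $c=1$ and $x_0=x_1=z=0$. If $s=0$ and $x_1\ne0$, then $c=-1$ and $x_0=z=0$. Neither point lies on $\widetilde V_+$. If $s=x_1=0$, then $x_0,z\ne0$ and $c^2=c^4=-1$, which is impossible. So $Z_+$ is an Enriques surface, and $F$ is a smooth elliptic curve on it. This gives (A2).

The neck is admissible, and Theorem~A follows from Theorem~\ref{t:main}. \qed

The union of a K3 surface and an Enriques surface that appears for $p=2$ should be compared with the reducible stable surfaces in \cite{RT}. We do not use that description.

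\begin{proof}[Proof of Corollary~C]
The plumbing $C_{p,1}$ has $p-1$ spheres, and $K_X^2=p-1$. So each rational blow-up $Z$ is simply connected with $c_1^2=0$, and $b^+(Z)$ is $5$ or $7$. A complex surface with these invariants is either a minimal elliptic surface or a blow-up of a surface of general type. In the first case all basic classes are multiples of one class \cite{FS1}, which Proposition~\ref{p:sw} excludes. In the second case there are finitely many diffeomorphism types, because minimal surfaces of general type with given $\chi$ form a bounded family. This proves the first statement.

The complement of the zero section in $T^*\R P^2$ is symplectomorphic to $(\C^2-\{0\})/(\Z/4)$, with $\Z/4$ acting by scalars. So collapsing one of the projective planes in Theorem~A(a) to a point gives a symplectic orbifold with one point of type $\frac14(1,1)$, whose smoothing is $X$. It has $[\omega]=K$ and $K^2=1$, since this does not change rational cohomology. Its diffeomorphism type determines the exterior of the projective plane, so these orbifolds are pairwise non-diffeomorphic.
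\end{proof}

\section{Necks of every type}\label{sec:B}

We write $[b_1,\dots,b_r]=b_1-1/(b_2-1/(\cdots-1/b_r))$. Suppose that a surface $F$ meets once the first sphere in a chain of spheres with squares $-b_1,\dots,-b_r$, where all $b_i\ge2$ and $[b_1,\dots,b_r]=p/a$. Contracting the chain gives a cyclic quotient point of order $p$ on $F$. Inverting the intersection matrix of the chain shows that
\begin{equation}\label{eq:corr}
F^2\ \text{increases by}\ a/p .
\end{equation}

\begin{lemma}\label{l:side}
For all coprime $0<a<p$ there is a closed symplectic orbifold $V$ with one singular point, a cyclic quotient point of order $p$, and a symplectic torus $F$ through it, such that:
\begin{itemize}
\item $F^2=a/p$, and $V-F$ is simply connected;
\item the minimal resolution of $V$ has $b^+>1$, and the proper transform of $F$ has square zero.
\end{itemize}
\end{lemma}

\begin{proof}
Write $p/a=[b_1,\dots,b_r]$. Let $D$ be the Weinstein domain obtained by plumbing, in a linear chain, the cotangent disk bundles of a torus $F$ and of spheres $S_1,\dots,S_{r+1}$. Orient these Lagrangian surfaces so that consecutive ones intersect positively. By \cite{EMM}, a fillable contact $3$-manifold has a simply connected concave symplectic cap. Attach such a cap to $D$ to get a closed symplectic manifold $(Z,\omega)$. It is simply connected, because $\pi_1(\partial D)\to\pi_1(D)$ is onto. The classes $F$ and $S_1$ span an indefinite lattice, and $[\omega]$ is orthogonal to it. Hence $b^+(Z)>1$.

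The surfaces $F,S_1,\dots,S_r$ have nondegenerate intersection matrix, so some real cohomology class is positive on each of them. We can represent it by a closed form that restricts to an area form on each. To do so, correct any representative by $d\alpha$, where $\alpha$ extends suitable $1$-forms on the surfaces; an extension exists because the surfaces meet transversally. Adding a small multiple of this form to $\omega$ makes all the surfaces symplectic, and a small isotopy makes their intersections orthogonal \cite[Lemmas 1.6 and 2.3]{Go}. Now $F^2=0$ and $S_i^2=-2$. Blow up $b_i-2$ general points of $S_i$, for each $i\le r$.

The fundamental group of the complement of $F\cup S_1\cup\dots\cup S_r$ is normally generated by the meridians of these surfaces. The punctured sphere $S_{r+1}$ kills the meridian of $S_r$. A push-off of $S_r$ then kills the meridian of $S_{r-1}$, and so on down to the meridian of $F$. So this complement is simply connected.

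A neighborhood of the chain $S_1\cup\dots\cup S_r$ is toric \cite{Sy2}, and we may take the part of $F$ in it to lie over the first noncompact edge. Restoring the vertex of the polygon contracts the chain and gives $V$. By \eqref{eq:corr}, $F^2=a/p$ in $V$.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Choose $0<a<p$ with $aq\equiv1\pmod p$. Let $V_+$ and $V_-$ be the orbifolds that Lemma~\ref{l:side} gives for $a$ and $p-a$. A neighborhood of $F$ in $V_+$ is a disk orbibundle, with a Hamiltonian circle action rotating the fibers. Let $\rho\ge0$ be its moment map, with $F=\rho^{-1}(0)$.

Blow up a smooth point of $F$ equivariantly, with small size $2\eps$. In the local toric picture this cuts the corner off a quadrant. It creates one isolated fixed point, at the level $\rho=2\eps$ and with weights $(1,-1)$. It also lowers $F^2$ to $a/p-1=-(p-a)/p$. Put
\[
N=\{\eps\le\rho\le3\eps\},\qquad H=\rho-2\eps,
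\]
and let $M_+$ be the part of the blown-up orbifold beyond $N$. The cut of $M_+$ is $V_+$.

Line orbibundles over a torus with one cone point are classified by their degree. So the level $\rho=\eps$ is isomorphic, with the circle action reversed, to the boundary of a small neighborhood $\nu F\subset V_-$. Rescale $V_-$ so that the two reduced spaces have equal area. By Moser's theorem the isomorphism can be chosen to match the restrictions of the symplectic forms. The coisotropic neighborhood theorem then glues $M_-=V_--\nu F$ to $N$ along this level. This is the symplectic sum of \cite{Go}, for orbifolds. The singular points lie on $F$ and have been removed, so $X=M_-\cup N\cup M_+$ is a closed symplectic manifold.

It remains to identify the slice weight. Near its cone point, an orbibundle of degree $a/p$ is the quotient of $\C^2$ by $(\zeta,u)\mapsto(\mu\zeta,\mu^au)$, with $\mu^p=1$, and the circle rotates $u$. Rotating $u$ by $2\pi/p$ is thus equivalent to rotating $\zeta$ by $-2\pi q/p$. So $N$ is a $(p,q)$-neck. It is admissible by Lemma~\ref{l:side}, and Theorem~\ref{t:main} completes the proof.
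\end{proof}

\end{document}
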